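\documentclass[a4paper]{article}
\usepackage{amsthm,amssymb,amsmath,enumerate}
\usepackage[british]{babel}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem*{lcp}{Linear colouring problem}
\newtheorem*{fcc}{Frugal colouring conjecture}

\newcommand{\sm}{\setminus}
\newcommand{\lc}{\mathrm{lc}}

\title{Linear colouring and frugal colouring in planar graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that every planar graph of maximum degree $\Delta$ has a linear
colouring with $\Delta/2+O(1)$ colours, which answers an open question;
and that the frugal colouring conjecture of Amini, Esperet and van den Heuvel
holds up to an absolute additive constant. By the same argument, the chromatic
number and the fractional chromatic number of the square of a planar graph
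differ by at most a constant.
\end{abstract}

\section{Introduction}

We study two ways to limit how often a colour is repeated around a vertex:
frugal colouring and linear colouring. A proper vertex colouring is
\emph{$\beta$-frugal} if no colour occurs more than $\beta$ times in the
neighbourhood of any vertex. It is \emph{linear} if any two colour classes
induce a disjoint union of paths, that is, if it is $2$-frugal and no cycle
is $2$-coloured. The least numbers of colours in such colourings of $G$ are
denoted by $\chi_\beta(G)$ and $\lc(G)$. The first notion is due to Hind,
Molloy and Reed~\cite{HMR}, the second to Yuster~\cite{Yus}.

The neighbours of a vertex of maximum degree force
$\lc(G)\geq\lceil\Delta(G)/2\rceil+1$. In general the linear chromatic
number can be of order $\Delta(G)^{3/2}$, see~\cite{Yus}. For planar graphs
of large girth, on the other hand, it stays close to the lower
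bound~\cite{EMR,RW}; Cranston and Yu~\cite{CY} proved that
$\lceil\Delta(G)/2\rceil+4$ colours are enough if the girth is at least~$5$.
The main question left open by this line of work (see~\cite{CY}) is whether
any condition on short cycles is needed.

\begin{lcp}
Is there a constant $C$ such that $\lc(G)\leq\lceil\Delta(G)/2\rceil+C$
for all planar graphs~$G$?
\end{lcp}

Li, Wang and Raspaud~\cite{LWR} obtained
$\lc(G)\leq\lfloor 0.9\Delta(G)\rfloor+5$ for planar graphs with
$\Delta(G)\geq 52$. To our knowledge, not even the leading coefficient $1/2$
had been established.

For frugal colouring, Amini, Esperet and van den Heuvel~\cite{AEH07}
predicted that the answer depends on the parity of~$\beta$.

\begin{fcc}
Every planar graph $G$ of maximum degree $\Delta\geq\max\{2\beta,8\}$ satisfies
$\chi_\beta(G)\leq\lfloor\frac{\Delta-1}{\beta}\rfloor+3$ if $\beta$ is even, and
$\chi_\beta(G)\leq\lfloor\frac{3\Delta-2}{3\beta-1}\rfloor+3$ if $\beta$ is odd.
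\end{fcc}

A $1$-frugal colouring of $G$ is a colouring of its square $G^2$, and the case
$\beta=1$ is essentially Wegner's conjecture. That conjecture was confirmed
asymptotically by Havet, van den Heuvel, McDiarmid and Reed~\cite{HHMR}, and
very recently for all large~$\Delta$ in~\cite{Weg26}. For fixed $\beta\geq 2$,
the best bound we know of is $(3/2+o(1))\Delta/\beta$, which comes from merging
colours in a suitable colouring of~$G^2$; see~\cite{AEH07,HHMR}. As the square
may need $3\Delta/2$ colours, this route cannot reach the conjectured values.

We solve the linear colouring problem, and we prove the frugal colouring
conjecture with a larger constant in place of~$3$.

\begin{theorem}\label{thm:linear}
There is a constant $C$ such that $\lc(G)\leq\lceil\Delta(G)/2\rceil+C$ for
every planar graph~$G$.
\end{theorem}

\begin{theorem}\label{thm:frugal}
There is a constant $C$ such that, for every $\beta\geq 1$, every planar graph
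of maximum degree $\Delta$ has a $\beta$-frugal colouring with at most
\[
\frac{\Delta}{\beta}+C\quad\text{colours if $\beta$ is even,}\qquad
\frac{3\Delta}{3\beta-1}+C\quad\text{colours if $\beta$ is odd,}
\]
in which no path on four vertices is $2$-coloured.
\end{theorem}

Since a $2$-coloured cycle contains a $2$-coloured path on four vertices,
Theorem~\ref{thm:linear} follows from the case $\beta=2$ of
Theorem~\ref{thm:frugal}.

The method also applies to labellings. An \emph{$L(p,q)$-labelling} gives
integers to the vertices so that labels differ by at least $p$ at distance one
and by at least $q$ at distance two. The least possible difference between the
largest and the smallest label is $\lambda_{p,q}(G)$. We write $\chi_f$ for the
fractional chromatic number.

\begin{theorem}\label{thm:label}
There is a constant $C$ such that, for all integers $p\geq q\geq 1$ and every
planar graph $G$,
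\[
\lambda_{p,q}(G)\leq q\cdot\min\{\chi_f(G^2),\tfrac32\Delta(G)\}+Cp.
\]
In particular, $\chi(G^2)\leq\chi_f(G^2)+C+1$.
\end{theorem}

For fixed $p$ and $q$, the bound $(3/2+o(1))q\Delta(G)$ is proved
in~\cite{HHMR}. All three theorems remain true for graphs without a $K_{3,t}$
minor, with $C$ depending on~$t$, and so for graphs on any fixed surface.

Our approach is taken from the work of Bruhn, Lang and Stein~\cite{BLS} on
edge and total colourings of graphs of low treewidth. Using a lemma of Meeks
and Scott~\cite{MS}, they find a large star whose leaves have all their
neighbours in a set $U$ of bounded size. A colour occurs at most once at each
vertex of~$U$, so it can obstruct only boundedly many leaves, and this leaves
room to shift colours along the star. We cut an entire planar graph into stars
that have this property with respect to the stars preceding them, and then
permute the colours of one star after the other. The colouring that we start
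from is an edge-colouring of an auxiliary multigraph. Such multigraphs were
used for distance-two colouring in~\cite{HHMR,AEH13,Weg26}. A few vertices of
each star are rejected and later receive one of boundedly many extra colours,
a device familiar from Molloy and Reed's work on total colouring~\cite{MR}.

Section~\ref{sec:structure} provides the multigraph and the facts from which
the stars are built, and Section~\ref{sec:stars} contains the recolouring
argument. Theorem~\ref{thm:frugal} is derived in Section~\ref{sec:frugal}, and
Theorem~\ref{thm:label} in Section~\ref{sec:label}; either of these two
sections can be read without the other.

\section{A structural lemma}\label{sec:structure}

Graphs are finite and simple, while multigraphs may have parallel edges but no
loops. We write $N[z]=N(z)\cup\{z\}$ and $[n]=\{1,\ldots,n\}$. The theorems
are trivial for edgeless graphs, so we assume that $\Delta(G)\geq1$.

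In place of the bags of a tree decomposition we use the weak reachability sets
of Kierstead and Yang~\cite{KY}. Given a linear order $<$ on $V(G)$, let
$W_r(v)$ be the set of all $u$ for which there is a $v$--$u$ path of length at
most $r$ whose smallest vertex is~$u$. Note that $v\in W_r(v)$.

\begin{theorem}[van den Heuvel, Ossona de Mendez, Quiroz, Rabinovich and
Siebertz~\cite{HOQRS}]\label{thm:wcol}
The vertices of every planar graph can be ordered so that
$|W_r(v)|\leq\binom{r+2}{2}(2r+1)$ for all~$v$. For graphs without a $K_\ell$
minor, the same holds with a bound that depends only on $r$ and~$\ell$.
\end{theorem}

Call $G$ \emph{$(w,t)$-sparse} if it has no $K_{3,t}$ subgraph and its vertices
can be ordered so that $|W_4(v)|\leq w$ for all~$v$. By Theorem~\ref{thm:wcol},
planar graphs are $(135,3)$-sparse, and graphs without a $K_{3,t}$ minor are
$(w,t)$-sparse for some $w=w(t)$. We shall prove our theorems for all
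$(w,t)$-sparse graphs, with $C$ depending only on $w$ and~$t$. From now on, $G$
is such a graph, and a corresponding order is fixed.

Among the neighbours of a vertex $x$ that are smaller than $x$, the two smallest
are the \emph{parents} of~$x$. (If there are fewer than two such neighbours,
all of them are parents.) Put
\[
K(z)=\{x: z\text{ is a parent of }x\},\qquad A(z)=N[z]\sm K(z),\qquad
o(x)=\min N[x].
\]
Thus $o(x)$ is a parent of $x$, unless $x$ has no parent, in which case
$o(x)=x$.

The pairs of vertices that lie in a common closed neighbourhood are recorded in
two auxiliary objects. The first is a multigraph $M$, which has an edge $e_x$
for every $x\in V(G)$. This edge joins the two parents of $x$, where a missing
parent is replaced by a new vertex of degree~$1$. The edges of $M$ at a vertex
$z\in V(G)$ are then the $e_x$ with $x\in K(z)$, and so
\begin{equation}\label{eq:degree}
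\Delta(M)\leq\Delta(G).
\end{equation}
The second is a graph $F$ on $V(G)$. Distinct vertices $x,y$ are adjacent in
$F$ if there is a $z$ such that $x,y\in N[z]$ and at least one of $x,y$ lies
in~$A(z)$.

The first part of the next lemma resembles the decomposition of a planar graph
into two forests and a graph of bounded degree~\cite{Gon}. The use of $o(x)$ in
the last part goes back to van den Heuvel, Kierstead and Quiroz~\cite{HKQ}.

\begin{lemma}\label{lem:structure}
Let $k=w(tw^2+1)$. Then
\begin{enumerate}[\rm (a)]
\item $A(z)$ contains $z$ and all smaller neighbours of $z$, and
$|A(z)|\leq tw^2$;\label{a}
\item $F$ has an orientation in which all outdegrees are at most $k$;
and\label{b}
\item if $x,y\in N[z]$ and $o(y)\leq o(x)$, then $o(y)\in W_4(o(x))$.\label{c}
\end{enumerate}
\end{lemma}

\begin{proof}
All vertices of $K(z)$ are larger than $z$, which gives the first assertion
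of~\eqref{a}. The vertex $z$ and its smaller neighbours form the set $W_1(z)$.
Any other $x\in A(z)$ is a larger neighbour of $z$ that does not have $z$ as a
parent. Hence $x$ has two parents, both smaller than $z$, and these lie in
$W_2(z)\sm\{z\}$. As there is no $K_{3,t}$ in $G$, each pair of vertices in
$W_2(z)\sm\{z\}$ arises from at most $t-1$ such~$x$. Therefore
$|A(z)|\leq w+(t-1)\binom w2\leq tw^2$.

For~\eqref{b}, consider an edge $xy$ of $F$, and fix a vertex $z$ that witnesses
it. Suppose first that $x$ and $y$ are not both smaller than~$z$. Then we can
name them so that $z\leq x$ and $y\in A(z)$. Indeed, if one of them lies in
$K(z)$, call it~$x$; otherwise both lie in $A(z)$, and we let $x$ be the larger
one. Direct the edge from $x$ to~$y$. Since $z\in W_1(x)$, at most
$w\cdot tw^2$ edges leave $x$ in this way. If both ends are smaller than $z$,
say $y<x<z$, then $y\in W_2(x)$, and we again direct the edge from $x$ to~$y$.
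This accounts for at most $w$ further edges leaving~$x$.

For~\eqref{c}, note that consecutive terms of $o(x),x,z,y,o(y)$ are equal or
adjacent. We have $x\geq o(x)\geq o(y)$, and $z,y\geq o(y)$ because both lie
in~$N[y]$. So the sequence contains an $o(x)$--$o(y)$ path of length at most
$4$ whose smallest vertex is~$o(y)$.
\end{proof}

\section{Recolouring stars}\label{sec:stars}

An edge-colouring of $M$ may be read as a vertex colouring of $G$. It controls
the sets $K(z)$, but it disregards~$F$. In this section we show that the edges
of $F$ can be taken care of with a bounded number of additional colours. We
begin with a simple consequence of K\H onig's theorem.

\begin{lemma}\label{lem:matching}
Let $Y$ and $\Gamma$ be sets of the same size $n$, and let at most $bn$ of the
pairs in $Y\times\Gamma$ be blocked. Then all but at most $b$ elements of $Y$
can be matched to distinct elements of $\Gamma$ without using a blocked pair.
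\end{lemma}

\begin{proof}
Suppose that a largest matching of unblocked pairs has size $n-\ell$, where
$\ell\geq1$. By K\H onig's theorem there are $Y'\subseteq Y$ and
$\Gamma'\subseteq\Gamma$ with $|Y'|+|\Gamma'|=n+\ell$ such that all pairs in
$Y'\times\Gamma'$ are blocked. From $(n-|Y'|)(n-|\Gamma'|)\geq0$ we get
$\ell n\leq|Y'||\Gamma'|\leq bn$.
\end{proof}

A \emph{star} in a multigraph is a non-empty set of edges that are all incident
with one specified vertex, its \emph{centre}. Let $\vec F$ be a digraph whose
vertices are the edges of the multigraph. Two stars \emph{touch} if an edge of
one and an edge of the other have a common end, or are joined by an arc
of~$\vec F$ in either direction.

\begin{lemma}\label{lem:stars}
Let $h,k,s$ be positive integers, and put $m=2^{h+1}(2h+1)(h+1)k$. Let $H$ be a
multigraph, and let $\vec F$ be a digraph on $E(H)$ with all outdegrees at
most~$k$. Suppose that $E(H)$ is partitioned into a sequence of stars such that
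no arc of $\vec F$ joins two edges of the same star, and such that each star
touches at most $h$ earlier stars.

If $\varphi$ is a proper edge-colouring of $H$ with integers, then there is a
proper partial edge-colouring $\psi$ of $H$ such that
\begin{enumerate}[\rm (a)]
\item on each star $S$, it uses only colours from $\varphi(S)$;\label{sa}
\item $|\psi(e)-\psi(f)|\geq s$ whenever $e$ and $f$ are coloured and joined by
an arc; and\label{sb}
\item at most $ms$ edges of each star are uncoloured.\label{sc}
\end{enumerate}
\end{lemma}

\begin{proof}
Put $a=2(h+1)ks$. If $S$ is one of the stars and $z$ is not its centre, then the
edges of $S$ that end in $z$, if there are any, form a \emph{bunch at~$z$}. The
stars that have an edge at $z$ touch each other, so there are at most $h+1$ of
them. Number the bunches at $z$ by $1,2,\ldots$ in the order of their stars,
and call this number the \emph{rank} of the bunch. No rank exceeds $h+1$. An
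edge of a bunch $B$ is \emph{displaced} if $\psi$ gives it a colour that is not
in~$\varphi(B)$.

We define $\psi$ on one star after the other, and we never return to an earlier
star. Besides \eqref{sa}--\eqref{sc}, we ensure that
\begin{equation}\label{eq:rank}
\text{\em a bunch of rank $r$ contains at most $2^{r-1}a$ displaced edges.}
\end{equation}

Let $S$ be the next star and $v$ its centre. The coloured edges of the earlier
stars are called \emph{old}. For $e\in S$ and a colour $\gamma$, say that
$(e,\gamma)$ is \emph{blocked at $z$} if $z$ is an end of $e$ and some old edge
at $z$ has colour~$\gamma$. Say that $(e,\gamma)$ is \emph{blocked by $\vec F$}
if an arc joins $e$ to an old edge $f$ with $|\psi(f)-\gamma|<s$. If we give
edges of $S$ distinct colours from $\varphi(S)$ and avoid all blocked pairs,
then $\psi$ stays proper, and \eqref{sa} and~\eqref{sb} continue to hold.

\begin{claim}\label{cla:vertex}
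Let $z$ be a vertex at which the earlier stars have $r$ bunches. Then there are
at most $(2^r-1)a$ edges $e\in S$ for which $(e,\varphi(e))$ is blocked at~$z$.
\end{claim}

\begin{proof}
Let $e$ be such an edge, let $f$ be the old edge at $z$ with
$\psi(f)=\varphi(e)$, and let $T$ be the star of~$f$. Since $\varphi$ is proper,
no edge of $T$ at $z$ has colour $\varphi(e)$ under~$\varphi$. By~\eqref{sa},
then, $z$ is not the centre of~$T$. So $f$ lies in a bunch at $z$, and it is
displaced. Distinct edges $e$ yield distinct edges $f$, and the claim follows by
summing~\eqref{eq:rank} over the ranks $1,\ldots,r$.
\end{proof}

\begin{claim}\label{cla:arcs}
If $Y\subseteq S$ and $\Gamma$ is a set of $|Y|$ colours, then at most $a|Y|$
pairs in $Y\times\Gamma$ are blocked by~$\vec F$.
\end{claim}

\begin{proof}
The arcs that leave a given $e\in Y$ block at most $k(2s-1)$ pairs. To count
the pairs blocked by arcs that enter $Y$, fix $\gamma\in\Gamma$. An old edge
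that sends an arc to $Y$ belongs to one of the at most $h$ earlier stars that
touch $S$, and in each of these every colour occurs at most once. So at most
$h(2s-1)$ such edges have a colour that differs from $\gamma$ by less than $s$,
and each of them sends at most $k$ arcs. Altogether at most
$(h+1)k(2s-1)|Y|\leq a|Y|$ pairs are blocked.
\end{proof}

We now treat $S$ in three steps. First, we set aside all $e\in S$ for which
$(e,\varphi(e))$ is blocked at~$v$; they will remain uncoloured. At most $h$
earlier stars have an edge at $v$, so by Claim~\ref{cla:vertex} we lose at most
$(2^h-1)a$ edges. Let $S'$ be the set of the other edges of~$S$. Then
\begin{equation}\label{eq:centre}
\text{\em no old edge at $v$ has a colour from $\varphi(S')$.}
\end{equation}

Secondly, we permute colours inside the bunches. Let $B\subseteq S$ be a bunch
at $z$ of rank $r$, and put $Y=B\cap S'$ and $\Gamma=\varphi(Y)$.
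By~\eqref{eq:centre}, no pair in $Y\times\Gamma$ is blocked at~$v$. By
Claim~\ref{cla:vertex}, at most $(2^{r-1}-1)a$ colours of $\Gamma$ appear on old
edges at~$z$. Together with Claim~\ref{cla:arcs}, this shows that at most
$2^{r-1}a|Y|$ pairs are blocked. By Lemma~\ref{lem:matching} we can therefore
give distinct colours from $\Gamma$ to all but at most $2^{r-1}a$ edges of~$Y$.
We do so for every bunch of $S$; the colour sets of different bunches are
disjoint. No edge coloured in this step is displaced. Hence~\eqref{eq:rank} will
hold, however we colour the remaining edges of~$S'$.

Thirdly, we permute the remaining colours across the bunches. Let $Y$ now be the
set of uncoloured edges of $S'$, and let $\Gamma$ be the set of colours of
$\varphi(S')$ that were not used in the second step. Then $|Y|=|\Gamma|$, and
each bunch contains at most $2^ha$ edges of~$Y$. Fix $\gamma\in\Gamma$. The
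earlier stars that touch $S$ contain at most $h$ edges of colour~$\gamma$.
Thus there are at most $2h$ vertices at which a pair $(e,\gamma)$ can be
blocked. By~\eqref{eq:centre} none of them is $v$, so each of them is incident
with at most $2^ha$ edges of~$Y$. With Claim~\ref{cla:arcs} we find that at most
$(2^{h+1}h+1)a|Y|$ pairs in $Y\times\Gamma$ are blocked. Another application of
Lemma~\ref{lem:matching} colours all but at most $(2^{h+1}h+1)a$ edges of~$Y$.

The number of edges of $S$ left uncoloured is at most
\[
(2^h-1)a+(2^{h+1}h+1)a=2^h(2h+1)a=ms,
\]
which is~\eqref{sc}.
\end{proof}

Let us return to the $(w,t)$-sparse graph~$G$. In frugal colourings a colour may
be repeated within $K(z)$. To allow for this, we divide every set $K(z)$ into
three parts, possibly empty, which we call \emph{lanes}.

\begin{lemma}\label{lem:repair}
There is an integer $C_0=C_0(w,t)$ with the following property. Let $s$ and $D$
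be positive integers, let every $K(z)$ be divided into three lanes, and let
$\varphi:V(G)\to[D]$ be injective on every lane. Then there is a map
$\psi:V(G)\to[D+C_0s]$ such that
\begin{enumerate}[\rm (a)]
\item $|\psi(x)-\psi(y)|\geq s$ for every edge $xy$ of $F$;\label{ra}
\item $\psi$ is injective on every lane, and each value larger than $D$ occurs
at most once in each set $N[z]$; and\label{rb}
\item if $\psi(x)\leq D$, then $\psi(x)=\varphi(y)$ for a vertex $y$ that is
equal to $x$ or lies in a common lane with~$x$.\label{rc}
\end{enumerate}
\end{lemma}

\begin{proof}
Obtain $H$ from $M$ by splitting each $z\in V(G)$ into three vertices, each of
which keeps the edges $e_x$ with $x$ in one of the lanes of~$K(z)$. We identify
$x$ with~$e_x$. Then $\varphi$ is a proper edge-colouring of $H$, and the
orientation of $F$ from Lemma~\ref{lem:structure}\,\eqref{b} is a digraph
$\vec F$ on $E(H)$ with outdegrees at most~$k$. In particular, $F$ is
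$2k$-degenerate, and we can fix a partition of $V(G)$ into $2k+1$ sets that are
stable in~$F$.

For each $v\in V(G)$ we divide the set $\{x:o(x)=v\}$ into stars of $H$, and we
call $v$ the \emph{root} of these stars. If $o(v)=v$, then $\{v\}$ is a star by
itself. All other members of the set lie in $K(v)$, and we group them according
to their lane of $K(v)$ and their stable set. The centre of such a group is the
copy of $v$ that belongs to its lane. In this way we get at most $6k+4$ stars
with root $v$, and none of them contains an edge of~$F$. Order all stars by
their roots, breaking ties arbitrarily.

Call two stars \emph{close} if some set $N[z]$ meets both of them. Stars that
touch are close. If a star with root $v$ is close to an earlier star, then the
root of the latter lies in $W_4(v)$, by Lemma~\ref{lem:structure}\,\eqref{c}.
Consequently each star is close to at most $h=w(6k+4)$ earlier stars. Let $m$
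and $\psi$ be as provided by Lemma~\ref{lem:stars}.

It remains to colour at most $ms$ vertices in each star. Greedily give every
star a type in $\{0,\ldots,h\}$ so that close stars have different types. The
uncoloured vertices of a star of type $j$ receive distinct values from
\[
I_j=\{D+j(m+1)s+s+1,\ \ldots,\ D+(j+1)(m+1)s\},
\]
a set of size~$ms$. All values then lie in $[D+C_0s]$, where
$C_0=(h+1)(m+1)$.

Values from different sets among $[D],I_0,\ldots,I_h$ differ by at least~$s$.
The ends of an edge of $F$ lie in different stars, and these are close. Together
with Lemma~\ref{lem:stars}\,\eqref{sb}, this gives~\eqref{ra}. Two vertices of
$N[z]$ lie in the same star or in close stars, so they do not receive the same
value larger than~$D$. As the partial edge-colouring of $H$ was proper, we
obtain~\eqref{rb}. Finally, every star is a single vertex or is contained in a
lane, and so \eqref{rc} follows from Lemma~\ref{lem:stars}\,\eqref{sa}.
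\end{proof}

\section{Frugal colouring}\label{sec:frugal}

We need the following form of Petersen's $2$-factor theorem: the edges of a
multigraph of maximum degree at most $\Delta$ can be divided into
$\lceil\Delta/2\rceil$ subgraphs of maximum degree at most~$2$. The
edge-colourings of $M$ that we build from it are the standard ones for frugal
edge-colouring, compare~\cite{HSS,AEH07}.

\begin{proof}[Proof of Theorem~\ref{thm:frugal}]
Let $G$ be $(w,t)$-sparse, and put $\Delta=\Delta(G)$. We first observe what is
gained by respecting~$F$.

\begin{claim}\label{cla:F}
A proper colouring $c$ of $F$ is a proper colouring of $G$ without a
$2$-coloured path on four vertices. Moreover, a colour that occurs in $A(z)$
occurs only once in~$N[z]$.
\end{claim}

\begin{proof}
The last assertion holds by the definition of~$F$. Since $z\in A(z)$, it implies
that $c$ is proper on~$G$. Let $x_1x_2x_3x_4$ be a path in $G$, where we may
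assume that $x_3<x_2$. Then $x_3\in A(x_2)$ by
Lemma~\ref{lem:structure}\,\eqref{a}, and thus $c(x_1)\neq c(x_3)$. So $x_1$,
$x_2$ and $x_3$ have three different colours.
\end{proof}

It therefore suffices to find a proper colouring of $F$ that uses no colour more
than $\beta$ times in any set~$K(z)$. By~\eqref{eq:degree}, we can divide $M$
into $\lceil\Delta/2\rceil$ subgraphs of maximum degree at most~$2$. Each of
them has a proper edge-colouring with three colours.

For $\beta=1$, this gives a proper edge-colouring of $M$ with
$3\lceil\Delta/2\rceil$ colours. We apply Lemma~\ref{lem:repair} to it, with
$s=1$ and with each $K(z)$ as a single lane. The resulting colouring is as
required, and it has at most $3\lceil\Delta/2\rceil+C_0$ colours.

Now let $\beta\geq2$. Put $s=\lfloor\beta/2\rfloor$ and
\[
n=\begin{cases}
\lceil\Delta/\beta\rceil&\text{if $\beta$ is even,}\\
3\lceil\Delta/(3\beta-1)\rceil&\text{if $\beta$ is odd,}
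\end{cases}
\]
and let $D=sn$. If $\beta$ is even, then $D\geq\Delta/2$. If $\beta$ is odd, then
$3\beta-1=2(3s+1)$, and so $D+n/3=(3s+1)n/3\geq\Delta/2$. Allowing empty
subgraphs, we may thus denote our subgraphs of $M$ by $M_1,\ldots,M_D$ and, only
if $\beta$ is odd, by $M'_1,\ldots,M'_{n/3}$.

Set $\varphi(x)=i$ if $e_x$ lies in~$M_i$. Let $X$ be the set of those $x$ for
which $e_x$ lies in one of the $M'_i$; this set is empty if $\beta$ is even. The
union of the $M'_i$ has a proper edge-colouring with the $n$ colours
$s,2s,\ldots,ns$, and we use it to define $\varphi$ on~$X$.

Each value of $\varphi$ occurs at most twice in $K(z)\sm X$, so this set can be
divided into two lanes on which $\varphi$ is injective. As the third lane we take
$K(z)\cap X$. Let $\psi$ be the map given by Lemma~\ref{lem:repair}, and define
\[
c(x)=\lceil\psi(x)/s\rceil\in[n+C_0].
\]
By Lemma~\ref{lem:repair}\,\eqref{ra}, this is a proper colouring of~$F$.

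Consider a colour $j$ of $c$ and a set~$K(z)$. The colour corresponds to $s$
consecutive values of~$\psi$. If $j>n$, then all of these are larger than $D$,
and by Lemma~\ref{lem:repair}\,\eqref{rb} the colour occurs at most $s$ times
in~$K(z)$. Suppose that $j\leq n$. Again by~\eqref{rb}, it occurs at most $s$
times in each of the first two lanes. A lane that meets $X$ is contained in~$X$.
So Lemma~\ref{lem:repair}\,\eqref{rc} shows that $\psi(x)$ is a multiple of $s$
whenever $x\in X$ and $\psi(x)\leq D$. Hence a vertex of colour $j$ in the third
lane has $\psi(x)=js$, and there is at most one such vertex. In total, $j$ occurs
in $K(z)$ at most $2s=\beta$ times if $\beta$ is even, and at most $2s+1=\beta$
times if $\beta$ is odd.

The theorem follows, with $C=C_0+3$.
\end{proof}

Both bounds of Theorem~\ref{thm:frugal} are best possible apart from the value
of~$C$. For even $\beta$ this is clear, as every graph needs at least
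$\Delta/\beta$ colours. For odd $\beta$, take a triangle, replace each edge by
$\lfloor\Delta/2\rfloor$ parallel edges and subdivide all of them once. A colour
can be given to at most $\lfloor3\beta/2\rfloor=(3\beta-1)/2$ of the subdividing
vertices, and so at least $(3\Delta-3)/(3\beta-1)$ colours are necessary.

The exclusion of $K_{3,t}$ cannot be dropped, even for graphs of treewidth~$3$.
Start with four vertices, and for each three of them add $\Delta/3$ new vertices
adjacent to exactly these three. Any three new vertices have a common neighbour.
A $2$-frugal colouring therefore needs at least $2\Delta/3$ colours.

Our constant $C_0$ is exponential in $tw^4$, and hence enormous even for planar
graphs. The frugal colouring conjecture with the additive term $3$ is not
settled by our argument. Nor do we obtain a list version of
Theorem~\ref{thm:linear}, since Lemma~\ref{lem:stars} moves colours from one
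edge to another.

\section{Distance-two labelling}\label{sec:label}

Here we combine Lemma~\ref{lem:repair} with two bounds on the chromatic index
$\chi'$ of a multigraph. We write $\chi'_f$ for its fractional version, that is,
for the fractional chromatic number of the line graph.

\begin{theorem}[Shannon~\cite{Sha}; Chen, Jing and Zang~\cite{CJZ}]\label{thm:GS}
Every multigraph $H$ satisfies $\chi'(H)\leq\frac32\Delta(H)$ and
$\chi'(H)\leq\max\{\Delta(H)+1,\lceil\chi'_f(H)\rceil\}$.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:label}]
Let $G$ be $(w,t)$-sparse, and put $D=\chi'(M)$. If $e_x$ and $e_y$ have a common
end, then $x$ and $y$ have a common neighbour in~$G$. So the line graph of $M$ is
a subgraph of $G^2$, which means that $\Delta(M)\leq\chi'_f(M)\leq\chi_f(G^2)$.
From Theorem~\ref{thm:GS} and~\eqref{eq:degree} we deduce that
\[
D-1\leq\min\{\chi_f(G^2),\tfrac32\Delta(G)\}.
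\]

Apply Lemma~\ref{lem:repair} to a proper edge-colouring of $M$ with $D$ colours,
with $s=\lceil p/q\rceil$ and with each $K(z)$ as a single lane. Vertices that
are adjacent in $G$ are adjacent in $F$, so their values under $\psi$ differ by
at least~$s$. Two vertices with a common neighbour $z$ are adjacent in $F$ or lie
both in $K(z)$, and in either case their values are distinct. Thus $q\psi$ is an
$L(p,q)$-labelling of~$G$. As $qs\leq p+q\leq2p$, it shows that
\[
\lambda_{p,q}(G)\leq q(D+C_0s-1)\leq q(D-1)+2C_0p.
\]
This proves the first assertion with $C=2C_0$. The second is the case $p=q=1$,
since $\chi(G^2)=\lambda_{1,1}(G)+1$.
\end{proof}

Conversely, if we divide the labels of an $L(p,q)$-labelling with $p\geq q$ by
$q$ and round down, we obtain a proper colouring of~$G^2$. Hence
$\lambda_{p,q}(G)\geq q(\chi_f(G^2)-1)$, and Theorem~\ref{thm:label} determines
$\lambda_{p,q}(G)$ for every individual planar graph up to an error of~$O(p)$.

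\end{document}
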